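\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dual}[2]{\left\langle #1,#2\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Breathers of non-integrable equations]{Breathers of non-integrable generalized\\ Korteweg-de Vries and Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct exact, exponentially localized breathers for non-integrable generalized Korteweg-de Vries equations, and for nonlinear Klein-Gordon equations in dimensions one and three. For smooth nonlinearities, such solutions were known only for the modified Korteweg-de Vries, Gardner and sine-Gordon equations, and were expected to be specific to them. We show that a large class of focusing nonlinearities acquire a breather after a change which is arbitrarily small in $C^\infty$ and supported in a short interval. The proof treats the nonlinearity as an unknown. A modulated wave packet is a breather when a sequence of radiation coefficients vanishes. We show that the linearization of these coefficients with respect to the nonlinearity is a trigonometric moment problem with large gaps, and we cancel all of them at once by a Nash-Moser iteration.
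\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with the generalized Korteweg-de Vries equation
\begin{equation}\label{eq:gkdv}\tag{gKdV}
u_t+(u_{xx}+f(u))_x=0,
\end{equation}
where $u$ is real valued, $f\in C^\infty(\R)$ and $f(0)=f'(0)=0$. The known integrable cases are those where $f$ is a polynomial of degree at most three: the Korteweg-de Vries, modified Korteweg-de Vries (mKdV, $f(u)=u^3$) and Gardner equations.

Solitons exist for a wide range of nonlinearities. The mKdV equation also has multi-solitons, which describe elastic collisions, and breathers. A \emph{breather} is a finite energy solution which is periodic in time up to a translation in space, and which is not a traveling wave. The breathers of mKdV, found by Wadati~\cite{Wa}, are given for $\alpha,\beta>0$ by
\[
u=2\sqrt2\,\partial_x\arctan\left(\frac{\beta\sin\theta}{\alpha\cosh y}\right),
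\]
where
\begin{equation}\label{eq:phases}
\theta=\alpha\big(x+(\alpha^2-3\beta^2)t\big),\qquad y=\beta\big(x+(3\alpha^2-\beta^2)t\big).
\end{equation}
They are the two-solitons with complex speeds $(\beta\pm i\alpha)^2$. Their stability was proved by Alejo and Mu\~noz~\cite{AM}. The stability of multi-solitons on the whole time line was proved by Le Coz and Wang~\cite{LW} and by Koch and Tataru~\cite{KT}. Chen and Liu~\cite{CL} showed that generic localized solutions of mKdV resolve into solitons, breathers and radiation.

It is commonly expected that these structures disappear together with integrability, leaving only solitons and radiation at large times. Le Coz and Wang~\cite{LW} express this expectation for multi-solitons. For breathers the reason is simple. All the time harmonics of a breather resonate with linear waves, so infinitely many conditions must hold for it not to radiate. Our goal is to show that breathers nevertheless exist for non-integrable equations, including equations very far from the integrable ones.

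Given a nonlinearity $f_0$, set
\[
\mu(a)=\frac{2}{\pi a^2}\int_0^{2\pi}\int_0^{a\cos\theta}f_0(u)\,du\,d\theta .
\]
We call $a_0>0$ an \emph{admissible amplitude} if $\mu(a_0)>0$, $\mu'(a_0)>0$ and $\mu<\mu(a_0)$ on $(0,a_0)$. Admissible amplitudes exist as soon as $\mu$ takes a positive value: since $\mu(0^+)=0$, one may take the first point where $\mu$ reaches a positive regular value. For $f_0(u)=u^p$ with $p\geq3$ odd, every $a_0>0$ is admissible. We write $\T=\R/2\pi\Z$.

\begin{theorem}\label{thm:gkdv}
Let $f_0\in C^\infty(\R)$ with $f_0(0)=f_0'(0)=0$. Let $a_0$ be an admissible amplitude, $\beta=\sqrt{\mu(a_0)/3}$, and let $I\subset(0,a_0)$ be any nonempty open interval. For every large enough $\alpha$ there exist $g_\alpha\in C_c^\infty(I)$ and $U_\alpha\in C^\infty(\T\times\R)$ such that $u=U_\alpha(\theta,y)$, with $(\theta,y)$ given by~\eqref{eq:phases}, is a breather of~\eqref{eq:gkdv} with $f=f_0+g_\alpha$. All derivatives of $U_\alpha$ are $O(e^{-|y|/2})$, and for all $s,N\in\mathbb N$
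\[
\|g_\alpha\|_{C^s}\leq C_{s,N}\,\alpha^{-N},\qquad |U_\alpha(\theta,y)-A(y)\cos\theta|\leq C\alpha^{-1}e^{-|y|/2}.
\]
Here $A$ is the positive even solution of~\eqref{eq:envelope} below, with maximum $a_0$.
\end{theorem}

The same question is older for the nonlinear Klein-Gordon equation
\begin{equation}\label{eq:kg}\tag{KG}
u_{tt}-\Delta u+u=f(u),\qquad u:\R_t\times\R^d_x\to\R.
\end{equation}
Whether sine-Gordon is the only such equation with a breather has been asked since at least the early 1980s, see Brezis~\cite{Br}. Our proof answers this question too.

\begin{theorem}\label{thm:kg}
Let $d\in\{1,3\}$ and let $f_0\in C^\infty(\R)$ satisfy $f_0(u)=u^3+O(u^4)$ as $u\to0$. For every small enough $\eps>0$ there exist $g_\eps\in C_c^\infty((\eps/2,\eps))$ and a smooth radial solution $u$ of~\eqref{eq:kg} with $f=f_0+g_\eps$, which has period $2\pi/\sqrt{1-\eps^2}$ in time and decays exponentially in space with all its derivatives. For all $s,N\in\mathbb N$,
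\[
\|g_\eps\|_{C^s}\leq C_{s,N}\,\eps^N,\qquad
\Big|u(t,x)-\frac{2\eps}{\sqrt3}\,Q(\eps x)\cos\big(\sqrt{1-\eps^2}\,t\big)\Big|\leq C\eps^2e^{-\eps|x|/2},
\]
where $Q\in H^1(\R^d)$ is the positive radial solution of $-\Delta Q+Q=Q^3$.
\end{theorem}

We comment on these statements. The nonlinearity $f$ coincides with $f_0$ near $0$, and $0$ is interior to the range of the breather. So if $f_0(u)=u^5$ or $u^3+u^5$, for example, the breather is not a solution of an integrable equation in disguise. In Theorem~\ref{thm:gkdv} the amplitude may be large. Since $\mu(a)=f_0'''(0)a^2/16+O(a^4)$, every $f_0$ with $f_0'''(0)\geq0$, and in particular $u^4$, is a $C^\infty$ limit of nonlinearities for which~\eqref{eq:gkdv} has a breather. If $f_0$ is odd, $f$ can be taken odd (Remark~\ref{rmk:odd}).

It follows that non-integrability does not guarantee a resolution into solitons and radiation, and that a conjecture of this form needs a genericity or structural assumption on $f$, even in three dimensions. For instance, take $f_0(u)=u^3/(1+u^2)$ in Theorem~\ref{thm:kg}. Then $uf(u)<u^2$ for $u\neq0$, so~\eqref{eq:kg} has no nonzero stationary solution in $H^1$. Yet it has a finite energy solution which does not decay.

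The results have the following limits. The correction $g$ depends on the breather, so we do not obtain a continuous family of breathers for one equation. It is smooth but not analytic, and we leave the analytic case open. The breathers of Theorem~\ref{thm:gkdv} travel to the left. We claim nothing about their stability, nor about elastic collisions of solitons with real speeds.

Earlier rigorous results point in the opposite direction. For~\eqref{eq:gkdv}, inelasticity of collisions was proved in several regimes by Martel and Merle~\cite{MM} and Mu\~noz~\cite{Mu}, and Mu\~noz and Ponce~\cite{MP} excluded certain classes of small breathers. See also~\cite{Fr} on non-dispersive solutions, and~\cite{HRSY} for a recent numerical study. For~\eqref{eq:kg} in dimension one, Segur and Kruskal~\cite{SK} argued that small breathers of the $\phi^4$ model fail to exist because of radiation beyond all orders. Kichenassamy~\cite{Ki}, Denzler~\cite{De}, and Birnir, McKean and Weinstein~\cite{BMW} proved rigidity theorems for the family of sine-Gordon breathers in analytic settings. Kowalczyk, Martel and Mu\~noz~\cite{KMM} excluded small breathers which are odd in $x$. Gomide, Guardia, Seara and Zeng~\cite{GGSZ} excluded small single-bump breathers for generic odd analytic nonlinearities.

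The existence results known to us outside the integrable cases each give up one feature of the problem. The generalized breathers of Groves and Schneider~\cite{GS} and Lu~\cite{Lu} have small tails which need not decay, and the three-dimensional solutions of Scheider~\cite{Sc} decay too slowly to have finite energy. Breathers exist on lattices~\cite{MA} and in suitable periodic media~\cite{BCLS}, where spectral gaps remove the resonances. Explicit examples exist for nonlinearities which are singular at $0$, such as $u\log u^2$ or the sign function~\cite{AKT}. To our knowledge, Theorems~\ref{thm:gkdv} and~\ref{thm:kg} give the first finite energy breathers of non-integrable equations~\eqref{eq:gkdv} or~\eqref{eq:kg} with a smooth nonlinearity.

The new point is that the infinitely many resonance conditions can be solved for the nonlinearity. The $j$-th condition concerns a plane wave of large frequency $\lambda_j$. Changing $f$ near a value $a$ creates a source along the level curve $\{U=a\}$, and this source excites the wave at the two points where the curve is tangent to the wave fronts. The effect has size $\lambda_j^{-1/2}$, whereas the radiation to be canceled is smaller than any power of $\lambda_j^{-1}$.

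Several ingredients come from elsewhere. The envelope approximation and the smallness of the radiation are classical~\cite{SK,GS,Lu}. Linearized resonance conditions are the starting point of~\cite{De,BMW}. Tuning a potential to suppress successive harmonics was explored numerically by Cyncynates and Giurgica-Tiron~\cite{CG}. Moment problems with gaps go back to Ingham~\cite{In}. Inverting a Radon-type transform inside a Nash-Moser scheme, in order to meet infinitely many closing conditions, is in the spirit of Guillemin's construction of Zoll surfaces~\cite{Gu}.

The proof is arranged as follows. In Section~\ref{sec:prelim} we reduce both theorems to an equation for a profile on the cylinder $\T\times\R$ and we locate its resonances. In Section~\ref{sec:modified} we solve, for every nonlinearity close to the given one, a modified equation whose solution decays on both sides, with bounds uniform in the small parameter. In Section~\ref{sec:radiation} we introduce the radiation coefficients, whose vanishing makes this solution a true one, and we compute their derivative with respect to the nonlinearity. Section~\ref{sec:moment} is the heart of the paper: there we construct a right inverse of this derivative. In Section~\ref{sec:existence} we run the iteration and prove the theorems.

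\section{Preliminaries}\label{sec:prelim}

We treat all cases together. We set $d=1$ for~\eqref{eq:gkdv}, and $\kappa=(d-1)/2\in\{0,1\}$. Constants $C,c,C_s$ are positive. They may depend on $f_0$, $a_0$ and $I$, but not on the small parameter $\eps$ unless this is indicated.

\subsection{The profile equation}

Points of the cylinder $\mathcal C=\T\times\R$ are written $z=(\theta,y)$ and frequencies $k=(n,\zeta)$, with $n\in\Z$. We set $e_k(z)=e^{ik\cdot z}$ and $D=-i\nabla$. The pairing $\dual{h}{h'}=\int_{\mathcal C}hh'$ is bilinear, and $\hat h(k)=\dual{h}{e_{-k}}$. Let $G$ be the group of maps $z\mapsto\pm z$ for~\eqref{eq:gkdv}, and the group of the four maps $z\mapsto(\pm\theta,\pm y)$ for~\eqref{eq:kg}. A \emph{profile} is a real $G$-invariant function on $\mathcal C$.

For~\eqref{eq:gkdv} we look for $u=U(\theta,y)$ with the phases~\eqref{eq:phases}. We set $\eps=\beta/\alpha$, $F=f/(3\beta^2)$ and
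\[
P_\eps(k)=\xi^3-(3-\eps^2)\xi+2(1+\eps^2)n,\qquad \tilde P_\eps(k)=3\eps^2\xi,\qquad\text{where }\xi=n+\eps\zeta.
\]
Note that $\partial_x$ has symbol $i\alpha\xi$ and $\partial_t+\partial_x^3$ has symbol $-i\alpha^3P_\eps$. For~\eqref{eq:kg} we look for $u=\eps U(\sqrt{1-\eps^2}\,t,\eps|x|)$. We set $F(U)=\eps^{-3}f(\eps U)$ and
\[
P_\eps(k)=1-(1-\eps^2)n^2+\eps^2\zeta^2,\qquad \tilde P_\eps(k)=\eps^2 .
\]
For radial functions we have $y^\kappa\Delta U=\partial_y^2(y^\kappa U)$. So in all cases $u$ is a solution if the profile $U$ satisfies
\begin{equation}\label{eq:profile}
P_\eps(D)\,(y^\kappa U)=\tilde P_\eps(D)\,(y^\kappa F(U)).
\end{equation}
We define the $G$-invariant symbols
\[
m_\eps=\frac{\tilde P_\eps}{P_\eps},\qquad m_0(n,\zeta)=\frac{\mathbf 1_{|n|=1}}{1+\zeta^2}.
\]

\begin{lemma}\label{lem:symbol}
Let $\eps$ be small. On the lines $\Im\zeta=\pm\frac12$ we have
\begin{equation}\label{eq:symbol}
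|m_\eps-m_0|\leq C\eps,\qquad |m_\eps(k)|\leq C_\eps(1+|k|)^{-1/3}.
\end{equation}
The poles of $m_\eps$ with $|\Im\zeta|\leq\frac12$ are real and simple. They are the images under $G$ of a sequence $k_j=(n_j,\lambda_j)$, $j\geq0$, such that
\begin{equation}\label{eq:gaps}
\lambda_0\geq\frac1{2\eps},\qquad\lambda_{j+1}-\lambda_j\geq\frac1{2\eps},\qquad |n_j|\leq4\eps\lambda_j,\qquad|n_j-n_l|\leq2\eps|\lambda_j-\lambda_l|.
\end{equation}
\end{lemma}

\begin{proof}
We use repeatedly that $|\zeta^2-\lambda^2|\geq\frac12\max(|\zeta|,\lambda)$ on the two lines when $\lambda>0$.

For~\eqref{eq:kg}, we have $m_\eps(\pm1,\zeta)=m_0(\pm1,\zeta)$ and $m_\eps(0,\zeta)=\eps^2/(1+\eps^2\zeta^2)$. For the other modes,
\[
m_\eps(\pm n_j,\zeta)=\frac1{\zeta^2-\lambda_j^2},\qquad n_j=j+2,\qquad\lambda_j=\frac1\eps\sqrt{(1-\eps^2)n_j^2-1}.
\]
All the assertions follow.

For~\eqref{eq:gkdv}, it suffices by symmetry to consider $n=n_j:=-j$ with $j\geq0$. Let $\xi_j$ be the positive root of $\xi^3-(3-\eps^2)\xi=2(1+\eps^2)j$, and set $\lambda_j=(j+\xi_j)/\eps$. The sequence $\xi_j$ increases, with $\xi_0=\sqrt{3-\eps^2}$, $\xi_1=2$, $\xi_2>2.1$ and $\xi_j\geq j^{1/3}$. This gives~\eqref{eq:gaps}. We compute
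\[
m_\eps(0,\zeta)=\frac3{\zeta^2-\lambda_0^2},\qquad
m_\eps(-1,\zeta)=\frac1{1+\zeta^2}+\frac{2\zeta}{(\zeta-\lambda_1)(1+\zeta^2)} .
\]
The last term is $O(\eps)$ on the lines, as one sees by separating $|\zeta|\leq1/\eps$ and $|\zeta|\geq1/\eps$. For $j\geq2$,
\[
P_\eps=(\xi-\xi_j)\Big((\xi+\tfrac12\xi_j)^2+\tfrac34\xi_j^2-3+\eps^2\Big).
\]
When $|\Im\xi|\leq\eps/2$, the real part of the second factor is at least $c(|\xi|+\xi_j)^2$. Hence $\zeta=\lambda_j$ is the only pole in the strip, and $|m_\eps|\leq C\eps/(|\xi|+\xi_j)$ on the lines. This gives~\eqref{eq:symbol}.
\end{proof}

\subsection{The envelope}

Let $F_*=f_0/(3\beta^2)$ for~\eqref{eq:gkdv} and $F_*(U)=U^3$ for~\eqref{eq:kg}. The envelope equation is
\begin{equation}\label{eq:envelope}
-\Delta A+A=\bar F(A)\quad\text{in }\R^d,\qquad\bar F(a)=\frac1\pi\int_0^{2\pi}F_*(a\cos\theta)\cos\theta\,d\theta .
\end{equation}
For~\eqref{eq:gkdv} we take the solution with $A(0)=a_0$ and $A'(0)=0$. It satisfies $(A')^2=A^2(1-\mu(A)/\mu(a_0))$, so it is homoclinic to $0$ because $a_0$ is admissible. For~\eqref{eq:kg} we have $\bar F(a)=\frac34a^3$, and we take $A=2Q/\sqrt3$ and $a_0=A(0)$. Here $a_0>1$, since the equation for $Q$ at its maximum gives $Q(0)\geq1$. We recall that $-\Delta+1-3Q^2$ has no nonzero radial element in its kernel in $H^2(\R^3)$, see~\cite{We,Kw}.

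In all cases we view $A$ as a smooth even function of $y\in\R$. It is positive, $A'<0$ on $(0,\infty)$, and $y^\kappa A$ is $O(e^{-|y|})$ with all its derivatives. We set
\[
U_*=A(y)\cos\theta,\qquad V_*=F_*'(U_*).
\]

\subsection{Function spaces}

Let $w=2\cosh(y/2)$. We use the complex spaces $X^s=w^{-1}H^s(\mathcal C)$ and $X^s_-=wH^s(\mathcal C)$. The space $X^0_-$ is the dual of $X^0$, and transposes refer to this duality. Let $Y^s$ be the space of profiles $U$ with
\[
\|U\|_s:=\|y^\kappa U\|_{X^s}<\infty .
\]
Multiplication by $y^\kappa$ intertwines the radial Laplacian of $\R^d$ with $\partial_y^2$. Hence $\|U\|_s$ is equivalent to the norm of $wU$ in $H^s(\T\times\R^d)$, where $wU$ is seen as a radial function. In particular $Y^s$ is an algebra for $s\geq3$, and $\|wU\|_{C^s}\leq C_s\|U\|_{s+3}$.

Nonlinearities are real smooth functions on $J=[-2a_0,2a_0]$, and we write $|F|_s=\|F\|_{C^s(J)}$. Suppose that $F(0)=0$, that $U$ takes values in $J$, and that $|F|_2+\|U\|_4\leq C$. Let $\Lambda^2=1-\partial_\theta^2-\Delta$. For integer $s$, even and positive in the second inequality, we have the Moser estimates
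\begin{equation}\label{eq:moser}
\|F(U)\|_s\leq C_s(|F|_s+\|U\|_s),\qquad
\|\Lambda^sF(U)-F'(U)\Lambda^sU\|_0\leq C_s(|F|_s+\|U\|_{s-1}).
\end{equation}
Indeed, in a derivative of order $s$ of $F(U)$, a term containing $F^{(r)}(U)$ with $r\geq2$ is bounded by $C_s|F|_r\|U\|_{s-r+1}$, by the Gagliardo-Nirenberg inequalities for $\nabla U$. By interpolation this is at most $C_s(|F|_2\|U\|_{s-1}+|F|_s\|U\|_1)$.

\section{The Modified Profile Equation}\label{sec:modified}

Because of its real poles, the multiplier $m_\eps$ does not preserve decay. For $h\in X^0$ we define instead
\[
M^\pm h=e^{\mp y/2}\,m_\eps\big(D_\theta,D_y\pm\tfrac i2\big)\big(e^{\pm y/2}h\big),\qquad
M_\eps h=\frac{e^{y/2}M^+h+e^{-y/2}M^-h}{w}.
\]
Both $M^+h$ and $M^-h$ solve $P_\eps(D)W=\tilde P_\eps(D)h$. The first decays on the right and the second on the left, and $M_\eps h$ glues them together. The same formulas with $m_0$ give $M_0=(1-\partial_y^2)^{-1}\Pi$, where $\Pi$ is the projection on the modes $n=\pm1$. The modified equation is
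\begin{equation}\label{eq:modified}
y^\kappa U=M_\eps\big(y^\kappa F(U)\big).
\end{equation}
By~\eqref{eq:envelope}, $U_*$ solves it for $\eps=0$ and $F=F_*$. For $\delta>0$, let
\[
\mathcal N=\{F\in C^\infty(J):\ F(0)=F'(0)=0,\ |F-F_*|_9<\delta\}.
\]

\begin{proposition}\label{prop:modified}
Let $\delta$ be small enough, $0<\eps<\delta$ and $F\in\mathcal N$. Then~\eqref{eq:modified} has a unique solution $U$ in a fixed neighborhood of $U_*$ in $Y^7$, and
\begin{equation}\label{eq:close}
\|U-U_*\|_7\leq C(\eps+|F-F_*|_9).
\end{equation}
This solution belongs to every $Y^s$. With $V=F'(U)$, we have for all $s\in\mathbb N$
\begin{equation}\label{eq:tameU}
\|U\|_s+\|F(U)\|_s\leq C_s(1+|F|_{s+1}),\qquad\|V\|_{C^s}\leq C_s(1+|F|_{s+4}).
\end{equation}
\end{proposition}

The proof uses three lemmas on the linear operators involved.

\begin{lemma}\label{lem:M}
For every $s\geq0$, the operator $M_\eps-M_0$ has norm at most $C_s\eps$ on $X^s$, and $M_\eps$ maps $X^s$ into $X^{s+1/3}$. The operator $M_\eps$ commutes with $G$ and with complex conjugation. Its iterated commutators with $\partial_\theta$ and $\partial_y$ are bounded on $X^0$, uniformly in $\eps$.
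\end{lemma}

\begin{proof}
We have $M_\eps=\sum_\pm w^{-1}m_\eps(D_\theta,D_y\pm\frac i2)e^{\pm y/2}$. The functions $e^{\pm y/2}/w$ are bounded with all their derivatives, so the first two assertions follow from~\eqref{eq:symbol}. The symmetries hold because $m_\eps$ is $G$-invariant and has real coefficients; a change of sign of $y$ exchanges the two terms. In a commutator, the derivatives fall only on $w^{-1}$ and $e^{\pm y/2}$, and this does not increase their size.
\end{proof}

The operator $1-M_0V_*$ has a kernel, but not in the symmetry class of our solutions. We shall conjugate by plane waves, which break the symmetry, so we remove this kernel by a term of finite rank.

\begin{lemma}\label{lem:kernel}
The kernel $\mathcal Z$ of $1-M_0V_*$ in $X^0$ has finite dimension, its elements are $O(e^{-|y|})$ with all their derivatives, and it is orthogonal to $y^\kappa Y^0$. If $K$ is the orthogonal projection on $\mathcal Z$ in $L^2(\mathcal C)$, then $1-(M_0+K)V_*$ is invertible on every $X^s$.
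\end{lemma}

\begin{proof}
The elements of $\mathcal Z$ are the decaying functions $Z_1(y)\cos\theta+Z_2(y)\sin\theta$ with
\[
-Z_1''+Z_1=\bar F'(A)Z_1,\qquad-Z_2''+Z_2=\frac{\bar F(A)}AZ_2 .
\]
Each equation has at most one decaying solution up to a factor, and that solution is $O(e^{-|y|})$ with its derivatives. If $d=1$, then $\mathcal Z$ is spanned by $A'\cos\theta$ and $A\sin\theta$, which are odd in $z$. If $d=3$, the odd part of $Z_1$, divided by $y$, is a radial element of the kernel of $-\Delta+1-3Q^2$, so it vanishes. Thus $Z_1\cos\theta$ is even in $y$ and $Z_2\sin\theta$ is odd in $\theta$. In both cases $\mathcal Z$ is orthogonal to $y^\kappa Y^0$.

The operator $(M_0+K)V_*$ gains regularity and decay, so it is compact on $X^s$. It remains to prove injectivity. For $Z\in\mathcal Z$ we have $\Pi V_*Z=(1-\partial_y^2)Z$, hence
\begin{equation}\label{eq:positive}
\dual{V_*Z}{\bar Z}=\|Z\|_{L^2}^2+\|\partial_yZ\|_{L^2}^2 .
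\end{equation}
Let $W=(M_0+K)V_*W$ and $Z=KV_*W$. Since $M_0$ is symmetric,
\[
\dual{Z}{V_*\bar Z}=\dual{W-M_0V_*W}{V_*\bar Z}=\dual{V_*W}{\bar Z-M_0V_*\bar Z}=0 .
\]
By~\eqref{eq:positive}, $Z=0$. Then $W\in\mathcal Z$ and $V_*W$ is orthogonal to $\mathcal Z$, so $W=0$ by~\eqref{eq:positive} again.
\end{proof}

We set $\mathcal M=M_\eps+K$. This operator agrees with $M_\eps$ on $y^\kappa Y^0$, and it has the symmetry and commutator properties of Lemma~\ref{lem:M}. For $k\in\Z\times\R$ we set $T_k=e_{-k}\mathcal M^te_k$.

\begin{lemma}\label{lem:linear}
Let $V$ be smooth with bounded derivatives, and let $\eps$ and $\|V-V_*\|_{L^\infty}$ be small enough. Then for all $s\in\mathbb N$, the operator $1-\mathcal MV$ is invertible on $X^s$ and $1-T_kV$ is invertible on $X^s_-$. The inverses have norm at most $C_s(1+\|V\|_{C^s})$, uniformly in $k$.
\end{lemma}

\begin{proof}
Let first $s=0$. The operator $1-\mathcal MV$ is a small perturbation of $1-(M_0+K)V_*$, so it is invertible. Then $1-V\mathcal M$ has the inverse $1+V(1-\mathcal MV)^{-1}\mathcal M$. Transposing, and conjugating by the isometry $e_k$, we obtain the result for $1-T_kV$.

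We have $[\partial,T_k]=e_{-k}[\partial,\mathcal M^t]e_k$. So the iterated commutators of $T_k$ with derivatives are bounded on $X^0_-$, uniformly in $k$ and $\eps$. Let $(T,E^s)$ be $(\mathcal M,X^s)$ or $(T_k,X^s_-)$, and let $(1-TV)W=h$. Differentiating $s$ times, which is justified by difference quotients, and using the case $s=0$, we get
\[
\|W\|_{E^s}\leq C_s\Big(\|h\|_{E^s}+\sum_{r<s}\|V\|_{C^{s-r}}\|W\|_{E^r}\Big).
\]
We conclude by induction on $s$, since $\|V\|_{C^{s-r}}\|V\|_{C^r}\leq C_s\|V\|_{L^\infty}\|V\|_{C^s}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:modified}]
The map $(U,F)\mapsto F(U)$ is of class $C^1$ near $(U_*,F_*)$, from $Y^7\times\{F\in C^9(J):F(0)=0\}$ to $Y^7$. By Lemma~\ref{lem:kernel}, $1-M_0V_*$ is invertible on $y^\kappa Y^7$. The implicit function theorem, with $F$ and the operator $M_\eps$ as parameters, gives existence, uniqueness and~\eqref{eq:close}. Since $M_\eps$ gains one third of a derivative, $U$ belongs to every $Y^s$.

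We turn to the uniform bounds. Let $s$ be even and positive, and $L=(1-\partial_\theta^2-\partial_y^2)^{s/2}$, so that $Ly^\kappa=y^\kappa\Lambda^s$ on profiles. Applying $L$ to~\eqref{eq:modified} gives
\[
(1-\mathcal MV)(y^\kappa\Lambda^sU)=M_\eps\Big(y^\kappa\big(\Lambda^sF(U)-V\Lambda^sU\big)\Big)+[L,M_\eps]\big(y^\kappa F(U)\big).
\]
By Lemma~\ref{lem:M}, $[L,M_\eps]$ is uniformly bounded from $X^{s-1}$ to $X^0$. Using~\eqref{eq:moser} and the invertibility of $1-\mathcal MV$ on $X^0$, we obtain $\|U\|_s\leq C_s(|F|_s+\|U\|_{s-1})$. Interpolation absorbs the last term and gives $\|U\|_s\leq C_s(1+|F|_s)$ for even $s$. Together with~\eqref{eq:moser} for $F$ and for $F'$, this proves~\eqref{eq:tameU}.
\end{proof}

\section{The Radiation Coefficients}\label{sec:radiation}

From now on $U$ is the solution given by Proposition~\ref{prop:modified} and $V=F'(U)$. We define the \emph{radiation coefficients} $R(F)=(R_j(F))_{j\geq0}$ by
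\[
R_j(F)=\Re\dual{y^\kappa F(U)}{(-i)^\kappa e_{k_j}}.
\]
For a sequence $r$ we write $[r]_s=\sup_j\lambda_j^s|r_j|$. We fix an open interval $I$ whose closure lies in $(0,a_0)$. For $g\in C_c^\infty(I)$ we set $R'(F)g=\frac{d}{dt}R(F+tg)_{|t=0}$.

\begin{proposition}\label{prop:radiation}
Let $F\in\mathcal N$ and $g\in C_c^\infty(I)$.
\begin{itemize}
\item If $R(F)=0$, then $U$ solves~\eqref{eq:profile}.
\item For all $s\in\mathbb N$,
\begin{equation}\label{eq:Rbound}
[R(F)]_s\leq C_s(1+|F|_{s+1}).
\end{equation}
\item Let $s\geq7$ and $|F-F_*|_{s+4}\leq1$. Then $[R'(F)g]_s\leq C_s|g|_s$. If $F+g$ satisfies the same assumptions as $F$, then
\begin{equation}\label{eq:quadratic}
[R(F+g)-R(F)-R'(F)g]_s\leq C_s|g|_{s+1}^2 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $h=y^\kappa F(U)$. If $R(F)=0$, the symmetries of $h$ show that $\hat h$ vanishes on the $G$-orbit of each $k_j$, that is, at all poles of $m_\eps$ in the strip $|\Im\zeta|\leq\frac12$. For each $n$, the function $\hat h(n,\cdot)$ belongs to the Hardy space of this strip. The poles are simple, so $m_\eps\hat h(n,\cdot)$ belongs to it as well. By the Paley-Wiener theorem, $M^+h=M^-h$. Hence $y^\kappa U=M^+h$, which proves the first assertion.

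For any $h\in X^s$, integration by parts in $y$ gives
\begin{equation}\label{eq:decay}
|\dual h{e_{k_j}}|\leq C_s\lambda_j^{-s}\|h\|_{X^s}.
\end{equation}
So~\eqref{eq:Rbound} follows from~\eqref{eq:tameU}.

Let $U_t$ be the solution associated with $F_t=F+tg$, and let $V_t=F_t'(U_t)$ and $H_t=F_t(U_t)$. By Lemma~\ref{lem:linear} and the implicit function theorem, $U_t$ is a smooth function of $t$ with values in $Y^s$. Denoting $t$-derivatives by dots, we have $y^\kappa\dot U_t=\mathcal M(y^\kappa\dot H_t)$, $y^\kappa\ddot U_t=\mathcal M(y^\kappa\ddot H_t)$ and
\begin{equation}\label{eq:dots}
\dot H_t=g(U_t)+V_t\dot U_t,\qquad\ddot H_t=2g'(U_t)\dot U_t+F_t''(U_t)\dot U_t^2+V_t\ddot U_t .
\end{equation}
Lemma~\ref{lem:linear} and~\eqref{eq:tameU} give first $\|\dot U_t\|_s+\|\dot H_t\|_s\leq C_s|g|_s$, and then $\|\ddot U_t\|_s+\|\ddot H_t\|_s\leq C_s|g|_{s+1}^2$. The last assertion follows from~\eqref{eq:decay} and Taylor's formula.
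\end{proof}

The next lemma expresses $R'(F)$ through distorted plane waves. The important point is that their amplitudes are smooth uniformly in $j$ and $\eps$.

\begin{lemma}\label{lem:waves}
There exist functions $b_j$ such that $\psi_j=\Re\big((-iy)^\kappa b_je_{k_j}\big)$ is even in $z$ and
\begin{equation}\label{eq:Rprime}
R_j'(F)g=\int_{\mathcal C}g(U)\,\psi_j\,dz .
\end{equation}
On any fixed compact subset of $\mathcal C$, we have $\|b_j\|_{C^s}\leq C_s(1+|F|_{s+6})$ and $|b_j-1|\leq C\eps^{1/2}$, uniformly in $j$.
\end{lemma}

\begin{proof}
By~\eqref{eq:dots} we have $y^\kappa\dot H_0=(1-V\mathcal M)^{-1}(y^\kappa g(U))$. Transposing gives~\eqref{eq:Rprime} with
\[
b_je_{k_j}=(1-\mathcal M^tV)^{-1}e_{k_j},\qquad\text{that is,}\qquad b_j=(1-T_{k_j}V)^{-1}1 .
\]
The operator $\mathcal M^tV$ commutes with conjugation and with $z\mapsto-z$. Hence $b_j(-z)=\overline{b_j(z)}$ and $\psi_j$ is even. The constant function $1$ lies in every $X^s_-$, so Lemma~\ref{lem:linear} and~\eqref{eq:tameU} give
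\[
\|b_j\|_{X^s_-}\leq C_s(1+|F|_{s+4}).
\]
The $C^s$ bound follows from the Sobolev embedding.

Next, $b_j-1=(1-T_{k_j}V)^{-1}(T_{k_j}V)$, so $\|b_j-1\|_{X^0_-}\leq C\|\mathcal M^t(Ve_{k_j})\|_{X^0_-}$. We split $\mathcal M^t=(M_\eps-M_0)^t+(M_0+K)$. The first part has norm $O(\eps)$. For the second part we write
\[
i\lambda_jVe_{k_j}=\partial_y(Ve_{k_j})-(\partial_yV)e_{k_j}.
\]
The operators $M_0+K$ and $(M_0+K)\partial_y$ are bounded on $L^2$, and $V$ is bounded in $H^1$, so this part contributes $O(1/\lambda_j)=O(\eps)$. Thus $\|b_j-1\|_{X^0_-}\leq C\eps$. Interpolating with the bound in $X^4_-$ gives $\|b_j-1\|_{X^2_-}\leq C\eps^{1/2}$, which implies the last estimate.
\end{proof}

\section{The Moment Problem}\label{sec:moment}

We now show that the radiation coefficients can be moved independently of one another by changing $F$ on $I$. We fix a real function $\phi\in C_c^\infty(I)$ with $\int\phi=1$.

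\begin{proposition}\label{prop:inverse}
After reducing $\delta$, there exist an integer $q\geq9$ and $\eps_0>0$ with the following property. Let $0<\eps<\eps_0$ and $F\in\mathcal N$ with $|F-F_*|_q\leq1$. For every real sequence $r$ with all $[r]_s$ finite, there is a smooth function $\Psi(F)r$, supported in $\supp\phi$, such that $R'(F)\Psi(F)r=r$ and
\begin{equation}\label{eq:inverse}
|\Psi(F)r|_s\leq C_s\big([r]_{s+q}+|F|_{s+q}[r]_q\big),\qquad s\in\mathbb N.
\end{equation}
\end{proposition}

Consider a function $h$ on a fixed compact domain, depending on $\eps$, $F$ and possibly on indices $j,l$. We call it \emph{tame} if there is an integer $q$ such that
\[
\|h\|_{C^s}\leq C_s(1+|F|_{s+q})\quad\text{for all }s,\quad\text{whenever }|F-F_*|_q\leq1,
\]
with constants independent of $\eps,F,j,l$. We use the standard tame estimates for products, compositions and inverse maps, see~\cite[Part II, Section 2]{Ha}. They show that tameness is preserved by sums, products, derivatives and compositions, by reciprocals and square roots of functions bounded away from zero, and by solving an implicit equation whose relevant derivative is bounded away from zero. We perform finitely many such operations, and we increase $q$ each time without changing the notation. By~\eqref{eq:tameU} and Lemma~\ref{lem:waves}, $U$ and $b_j$ are tame.

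\subsection{Integration along level curves}

\begin{lemma}\label{lem:level}
Let $\delta$, and then $\eps$, be small enough, and let $|F-F_*|_q\leq1$. There exist a real tame function $S(a,\sigma)$ on $\bar I\times[-4\delta,4\delta]$ and complex tame functions $c_j(a)$ on $\bar I$, with $\partial_aS\leq-c$ and $|c_j|\geq c$, such that for all $g\in C_c^\infty(I)$
\begin{equation}\label{eq:moments}
R_j'(F)g=2\lambda_j^{-1/2}\Re\int_Ig(a)\,c_j(a)\,e^{i\Theta_j(a)}\,da,\qquad\Theta_j(a)=\lambda_jS\Big(a,\frac{n_j}{\lambda_j}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $I_1\subset(0,a_0)$ be a compact interval containing $\bar I$ in its interior. The set $\mathcal A=\{U_*\in I_1\}$ is a compact subset of $\{|\theta|<\pi/2,\ z\neq0\}$, and in this region
\[
z\cdot\nabla U_*=yA'(y)\cos\theta-A(y)\,\theta\sin\theta<0 .
\]
So $\mathcal A$ is an annulus which meets each ray from the origin in a segment. By~\eqref{eq:close}, $\|U-U_*\|_{C^4}\leq C\delta$. For small $\delta$, the set $\{U\in\bar I\}$ is therefore contained in $\mathcal A$, and each level set $\{U=a\}$ with $a\in\bar I$ is a closed curve
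\[
z(a,v)=\varrho(a,v)(\sin v,\cos v),\qquad v\in\T .
\]
The function $\varrho$ is tame, and the Jacobian $\mathcal J=-\varrho\,\partial_a\varrho$ is bounded below. Since $U$ is even, $z(a,v+\pi)=-z(a,v)$.

Consider the phase $\varphi(a,v,\sigma)=(\sigma,1)\cdot z(a,v)$. When $U=U_*$ and $\sigma=0$, it is the coordinate $y$ along the level curve. Its critical points in $v$ are then the points where $\partial_\theta U_*=0$, namely $v=0$ and $v=\pi$. Near $v=0$ the curve is a graph $y(\theta)$ with $y''(0)=A/A'<0$. So $v=0$ is a nondegenerate maximum. Its value is $A^{-1}(a)>0$, which has a negative derivative in $a$.

These properties persist when $\delta$ is small and $|\sigma|\leq4\delta$. Thus $\varphi$ has a single critical point $v_c(a,\sigma)$ in $|v|\leq3\pi/4$. It is close to $0$, and the critical value $S(a,\sigma)=\varphi(a,v_c,\sigma)$ satisfies $\partial_aS\leq-c$. On the whole interval $|v|\leq3\pi/4$, the formula
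\[
\tau=(v-v_c)\left(-\int_0^1(1-t)\,\partial_v^2\varphi\big(a,v_c+t(v-v_c),\sigma\big)\,dt\right)^{1/2}
\]
defines a coordinate with $\partial_v\tau\geq c$ and $\varphi=S-\tau^2$. The functions $v_c$, $S$ and $\tau$ are tame.

Let $\chi\in C^\infty(\T)$ be supported in $|v|\leq2\pi/3$ and satisfy $\chi(v)+\chi(v+\pi)=1$. Since $g(U)\psi_j$ is even, we may insert the factor $2\chi(v)$ in~\eqref{eq:Rprime}. We take $\sigma=n_j/\lambda_j$, which is allowed by~\eqref{eq:gaps}, so that $k_j\cdot z=\lambda_j\varphi$. In the variables $(a,\tau)$ we obtain~\eqref{eq:moments} with
\[
c_j(a)=\lambda_j^{1/2}\int_\R B_j(a,\tau)e^{-i\lambda_j\tau^2}d\tau,\qquad B_j=\frac{\chi\,\mathcal J\,(-iy)^\kappa\,b_j}{\partial_v\tau}.
\]
The function $B_j$, extended by zero, is tame and supported in a fixed bounded set. For any function $B$ with such a support, Parseval's formula gives the stationary phase estimate
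\[
\Big|\lambda^{1/2}\int_\R B(\tau)e^{-i\lambda\tau^2}d\tau-\sqrt\pi\,e^{-i\pi/4}B(0)\Big|\leq C\lambda^{-1}\|B\|_{C^3}.
\]
Applied to $\partial_a^sB_j$, it shows that $c_j$ is tame. At $\tau=0$ we have $\chi=1$, $y\geq c$, and $|b_j|\geq\frac12$ by Lemma~\ref{lem:waves}. Hence $|B_j(a,0)|\geq c$. Since $\lambda_j\geq1/(2\eps)$, it follows that $|c_j|\geq c$ for small $\eps$.
\end{proof}

\subsection{An almost biorthogonal family}

We define the real functions and the matrix
\[
\phi_l=\phi\,\Re\big(c_l^{-1}e^{-i\Theta_l}\big),\qquad E_{jl}=\lambda_j^{1/2}R_j'(F)\phi_l-\mathbf 1_{j=l}.
\]
Set $\omega_{jl}=|\lambda_j-\lambda_l|$ for $j\neq l$, and $\omega_{jj}=\lambda_j$. By~\eqref{eq:gaps},
\begin{equation}\label{eq:sums}
\sum_l\lambda_l^{-2}+\sup_j\sum_l\omega_{jl}^{-2}\leq C\eps^2 .
\end{equation}

\begin{lemma}\label{lem:matrix}
For $\eps$ small and $|F-F_*|_q\leq1$, we have $|E_{jl}|\leq C_s(1+|F|_{s+q})\,\omega_{jl}^{-s}$ for all $s\in\mathbb N$.
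\end{lemma}

\begin{proof}
By~\eqref{eq:moments},
\[
E_{jl}+\mathbf 1_{j=l}=\Re\int\phi\,\frac{c_j}{c_l}\,e^{i(\Theta_j-\Theta_l)}da+\Re\int\phi\,\frac{c_j}{\bar c_l}\,e^{i(\Theta_j+\Theta_l)}da .
\]
For $j=l$ the first integral equals $1$. In all the other integrals we write the phase as $(\lambda_j\pm\lambda_l)S_{jl}^\pm(a)$.

The function $S^+_{jl}$ is a convex combination of two functions $S(\cdot,\sigma)$. For $S^-_{jl}$, we integrate the gradient of $(n,\lambda)\mapsto\lambda S(a,n/\lambda)$ along the segment from $k_l$ to $k_j$. If $\sigma(t)$ is the value of $n/\lambda$ on this segment, we get
\[
S_{jl}^-(a)=\int_0^1\left(S+\Big(\frac{n_j-n_l}{\lambda_j-\lambda_l}-\sigma(t)\Big)\partial_\sigma S\right)(a,\sigma(t))\,dt .
\]
By~\eqref{eq:gaps}, the coefficient of $\partial_\sigma S$ is at most $6\eps$ in absolute value. Hence both functions $S^\pm_{jl}$ are tame, and their derivatives are at most $-c$ when $\eps$ is small.

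We take $S^\pm_{jl}$ as the variable of integration. The new amplitude is tame and compactly supported. Integrating by parts $s$ times gives the result, since $\lambda_j+\lambda_l\geq\omega_{jl}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
By Lemma~\ref{lem:matrix} with $s=2$ and by~\eqref{eq:sums}, we can increase $q$ and choose $\eps_0$ so that $\sup_j\sum_l|E_{jl}|\leq\frac14$. Since $\lambda_j^s\leq2\lambda_l^s+C_s\omega_{jl}^s$, Lemma~\ref{lem:matrix} with $s+2$ then gives, for any sequence $\eta$,
\[
[E\eta]_0\leq\tfrac14[\eta]_0,\qquad[E\eta]_s\leq\tfrac12[\eta]_s+C_s(1+|F|_{s+q})[\eta]_0 .
\]
By induction, $[E^\nu\eta]_s\leq2^{-\nu}\big([\eta]_s+4C_s(1+|F|_{s+q})[\eta]_0\big)$. So the Neumann series for $(1+E)^{-1}$ converges in all these norms. We set
\[
\eta=(1+E)^{-1}\big(\lambda_j^{1/2}r_j\big)_{j\geq0},\qquad\Psi(F)r=\sum_l\eta_l\phi_l .
\]
Then $[\eta]_s\leq C_s([r]_{s+1}+|F|_{s+q}[r]_1)$. The estimates for products and compositions give
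\[
|\phi_l|_s\leq C_s\big(\lambda_l^s+\lambda_l(1+|F|_{s+q})\big).
\]
By~\eqref{eq:sums}, the series defining $\Psi(F)r$ converges in every $C^s$, and
\[
|\Psi(F)r|_s\leq C_s\big([\eta]_{s+2}+(1+|F|_{s+q})[\eta]_3\big).
\]
This implies~\eqref{eq:inverse} after a last increase of $q$. Finally, by~\eqref{eq:moments} we may apply $R_j'(F)$ term by term, and we find $R_j'(F)\Psi(F)r=\lambda_j^{-1/2}((1+E)\eta)_j=r_j$.
\end{proof}

\section{Existence of Breathers}\label{sec:existence}

The numbers $\delta\leq1$ and $q$ are now fixed. Both theorems will follow from the next result.

\begin{proposition}\label{prop:zero}
Let $F^\eps\in C^\infty(J)$ satisfy $F^\eps(0)=(F^\eps)'(0)=0$ and $|F^\eps-F_*|_s\leq C_s\eps$ for all $s$. For $\eps$ small enough there exists $g\in C_c^\infty(I)$ such that
\[
R(F^\eps+g)=0,\qquad|g|_s\leq C_{s,N}\,\eps^N\quad\text{for all }s,N\in\mathbb N .
\]
\end{proposition}

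We use the Nash-Moser scheme in the form given by Saint Raymond~\cite{SR}. We include the proof because we need uniformity in $\eps$.

\begin{proof}
Let $\tilde\phi\in C_c^\infty(I)$ be equal to $1$ on $\supp\phi$. Let $\rho$ be a real Schwartz function with $\hat\rho=1$ near $0$. For $\gamma$ supported in $\supp\phi$ and $N\geq1$, set $\Sigma_N\gamma=\tilde\phi\cdot(N\rho(N\cdot)*\gamma)$. Then
\begin{equation}\label{eq:smoothing}
|\Sigma_N\gamma|_{s+t}\leq C_{s,t}N^t|\gamma|_s,\qquad|\gamma-\Sigma_N\gamma|_s\leq C_{s,t}N^{-t}|\gamma|_{s+t}.
\end{equation}
We define $N_\nu=\eps^{-(3/2)^\nu}$, $F_0=F^\eps$ and
\[
\gamma_\nu=-\Psi(F_\nu)R(F_\nu),\qquad g_\nu=\Sigma_{N_\nu}\gamma_\nu,\qquad F_{\nu+1}=F_\nu+g_\nu,\qquad\mathcal E_\nu=[R(F_\nu)]_q .
\]
These are well defined as long as
\begin{equation}\label{eq:stay}
|F_\nu-F_*|_{2q}<\delta .
\end{equation}

We first bound the high norms, assuming~\eqref{eq:stay} up to step $\nu$. By~\eqref{eq:Rbound} and~\eqref{eq:inverse},
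\begin{equation}\label{eq:gamma}
|\gamma_\nu|_0\leq C\mathcal E_\nu,\qquad|\gamma_\nu|_s\leq C_s(1+|F_\nu|_{s+2q}).
\end{equation}
With~\eqref{eq:smoothing}, this gives $1+|F_{\nu+1}|_s\leq C_sN_\nu^{2q}(1+|F_\nu|_s)$ for $s\geq2q$. We have $N_0\cdots N_{\nu-1}\leq N_\nu^2$, and $C_s^\nu\leq C_s'N_\nu^q$ when $\eps\leq\frac12$. Therefore, for every $s$,
\begin{equation}\label{eq:high}
|F_\nu|_s+|\gamma_\nu|_s+|g_\nu|_s\leq C_sN_\nu^{5q}.
\end{equation}
The exponent does not depend on $s$.

Let $p\geq10q$ be an integer. We claim that there is $\eps_p>0$ such that, for $\eps<\eps_p$ and all $\nu$, condition~\eqref{eq:stay} holds and
\begin{equation}\label{eq:low}
\mathcal E_\nu\leq N_\nu^{-p}.
\end{equation}
Since $\lambda_j\geq1/(2\eps)$, estimate~\eqref{eq:Rbound} gives $\mathcal E_0\leq(2\eps)^{p+1}[R(F_0)]_{q+p+1}\leq C_p\eps^{p+1}$. So the claim holds for $\nu=0$. Assume it up to step $\nu$. By~\eqref{eq:smoothing} and~\eqref{eq:gamma}, we have $|g_{\nu'}|_{2q}\leq CN_{\nu'}^{2q-p}$ for $\nu'\leq\nu$. The sum of these terms is $O(\eps)$, so~\eqref{eq:stay} holds at step $\nu+1$. Since $R(F_\nu)+R'(F_\nu)\gamma_\nu=0$, Proposition~\ref{prop:radiation} gives
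\[
\mathcal E_{\nu+1}\leq C|g_\nu-\gamma_\nu|_{2q}+C|g_\nu|_{2q}^2\leq C_pN_\nu^{-2p}+CN_\nu^{4q-2p}.
\]
For the first term we used~\eqref{eq:high} and~\eqref{eq:smoothing} with $t=2p+5q$. As $p\geq10q$, the right-hand side is at most $C_pN_\nu^{-q}N_{\nu+1}^{-p}$. This proves the claim, provided $C_p\eps_p^q\leq1$.

By interpolation between~\eqref{eq:high} and the bound $|g_\nu|_0\leq CN_\nu^{-p}$,
\[
|g_\nu|_s\leq C_s|g_\nu|_0^{1/2}|g_\nu|_{2s}^{1/2}\leq C_sN_\nu^{-(p-5q)/2}.
\]
Take first $p=10q$. For $\eps<\eps_{10q}$, the series $g=\sum g_\nu$ converges in every $C^s$, with $|g|_s\leq C_s$, and $g$ is supported in $\supp\tilde\phi$. By~\eqref{eq:low} and the continuity of $R$, we have $R(F^\eps+g)=0$. The iteration does not depend on $p$. So for each $p$ we also have $|g|_s\leq C_s\eps^{(p-5q)/2}$ when $\eps<\eps_p$, which gives the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gkdv}]
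Shrinking $I$, we may assume that its closure lies in $(0,a_0)$. We apply Proposition~\ref{prop:zero} with $\eps=\beta/\alpha$ and $F^\eps=F_*$. We set $g_\alpha=3\beta^2g$, and we let $U_\alpha$ be the profile associated with $F_*+g$. By Proposition~\ref{prop:radiation} it solves~\eqref{eq:profile}, so $u=U_\alpha(\theta,y)$ solves~\eqref{eq:gkdv} with $f=f_0+g_\alpha$. The estimates on $U_\alpha$ follow from~\eqref{eq:close}, \eqref{eq:tameU} and the Sobolev embedding.

Since $U_\alpha$ is $2\pi$-periodic in $\theta$, we have
\[
u(t+T,x)=u\big(t,x+(3\alpha^2-\beta^2)T\big),\qquad T=\frac{\pi}{\alpha(\alpha^2+\beta^2)}.
\]
The linear map $(t,x)\mapsto(\theta,y)$ is invertible. If $u$ were a traveling wave, $\partial_\theta U_\alpha$ and $\partial_yU_\alpha$ would therefore be linearly dependent. This is false for $U_*$, hence for $U_\alpha$ when $\alpha$ is large. So $u$ is a breather.
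\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kg}]
We apply Proposition~\ref{prop:zero} with $I=(\frac12,1)$ and $F^\eps(U)=\eps^{-3}f_0(\eps U)$. The assumption on $F^\eps$ follows from Taylor's formula. We set $g_\eps(u)=\eps^3g(u/\eps)$. Then $\|g_\eps\|_{C^s}\leq\eps^{3-s}|g|_s$, which is $O(\eps^N)$ for every $N$. Let $U$ be the profile associated with $F^\eps+g$. By Proposition~\ref{prop:radiation}, $u=\eps U(\sqrt{1-\eps^2}\,t,\eps|x|)$ solves~\eqref{eq:kg} with $f=f_0+g_\eps$. Its smoothness, its decay and the stated approximation follow from~\eqref{eq:close} and~\eqref{eq:tameU}.
\end{proof}

\begin{remark}\label{rmk:odd}
If $f_0$ is odd, we can keep $f$ odd by using a correction supported in $I\cup(-I)$. Indeed, when $F$ is odd, uniqueness gives $U(\theta+\pi,y)=-U(\theta,y)$. Hence $R_j(F)=0$ for even $n_j$. For odd $n_j$ we have $\psi_j(\theta+\pi,y)=-\psi_j(\theta,y)$, so~\eqref{eq:Rprime} is unchanged when $g$ is replaced by its odd part. The estimates of Section~\ref{sec:radiation} only use that $g$ vanishes near $0$. It thus suffices to replace each $g_\nu$ by its odd part in the iteration.
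\end{remark}

\end{document}
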